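\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\LE}{\operatorname{LE}}

\begin{document}

\title{Droplet excitations and static avalanches\\ in a pinned periodic elastic medium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

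\begin{abstract}
We study the ground state of the discrete Gaussian model on a uniformly disordered substrate in dimensions $d=2$ and $d=3$. This is the strongly pinned form of the Cardy--Ostlund glass and of the Bragg glass. We prove the Fisher--Huse droplet scaling hypothesis for this model: the cheapest compact excitation of linear size $\ell$ around a given site has energy of order $\ell^{d-2}$, and the rescaled energy has a positive density at zero, uniformly in the volume. We also show that the jumps of the ground state under an increasing force have the conjectured size exponent $\tau=2-2/d$. The proofs express the density of soft excitations through two-component spanning forests, apply the Brunn--Minkowski inequality, and estimate the size of a forest component up to constants.

\vskip 0.2cm
\noindent{\it MSC2020 subject classifications:} 82B44; 60K35; 05C05
\end{abstract}

\section{Introduction and main results}\label{sec1}

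Elastic media pinned by quenched periodic disorder are basic examples of glassy systems in finite dimension. They model flux line lattices, charge density waves and crystal surfaces growing on a disordered substrate. Their low temperature phase is known as the Cardy--Ostlund glass \cite{CO} in dimension two and as the Bragg glass \cite{GL} in dimension three. A standard lattice version, corresponding to strong pinning, is the discrete Gaussian model on a disordered substrate. The physics literature is surveyed in \cite{Wiese}.

The model is defined as follows. Write $\|\cdot\|$ for the supremum norm, $B(x,r)=\{y\in\Z^d:\|y-x\|\le r\}$ and $B_r=B(0,r)$. Fix an integer $L\ge1$ and put $\Lambda=B_L$. The substrate $a=(a_x)_{x\in\Lambda}$ consists of independent random variables, uniform on $[0,1)$. A configuration is a vector $u\in a+\Z^\Lambda$, extended by zero outside $\Lambda$. Its energy is
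\begin{equation}\label{H}
H(u)=\frac12\sum_{\{x,y\}}(u_x-u_y)^2,
\end{equation}
where the sum runs over the edges of $\Z^d$. Almost surely $H$ has a unique minimizer $\varphi$, the ground state. Raising a set $A\subseteq\Lambda$ by one period costs
\[
\cE(A)=H(\varphi+\one_A)-H(\varphi)\ge0 .
\]

Fisher and Huse \cite{FH86,FH88} proposed that the low temperature behaviour of a glass is governed by droplets, the cheapest compact excitations of a given size around a given point. Their central hypothesis has two parts. The droplet of linear size $\ell$ has energy of order $\ell^\theta$, and its energy divided by $\ell^\theta$ has a law with positive density at zero. For an elastic medium with roughness exponent $\zeta$ the predicted value is $\theta=d-2+2\zeta$, and periodic disorder has $\zeta=0$; see \cite{BL,LW}. To state this precisely, fix $\delta>0$ and define, for integers $\ell\le L$,
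\begin{equation}\label{droplet}
\cD_\ell=\{A:\ A\text{ is connected},\ 0\in A\subseteq B_\ell,\ |A|\ge\delta|B_\ell|\},
\qquad \cE_\ell=\min_{A\in\cD_\ell}\cE(A).
\end{equation}

A second prediction concerns the response to a uniform force $f\in\R$. Let $\varphi^f$ minimize
\[
H_f(u)=H(u)-f\sum_{x\in\Lambda}u_x .
\]
As $f$ increases, $\varphi^f$ changes by jumps of the form $\one_A$ (see Proposition \ref{propaval}). Such a jump is called a static avalanche, or shock, of size $|A|$. The density of avalanches of size $s$ is expected to decay like $s^{-\tau}$ with
\begin{equation}\label{NF}
\tau=2-\frac{2}{d+\zeta}.
\end{equation}
This relation goes back to Narayan and Fisher \cite{NF} in the context of depinning. Le Doussal and Wiese \cite{LW} asked whether it also holds for ground states. They obtained it from the functional renormalization group to first order in $4-d$, and left open whether it fails at higher order. Define
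\begin{equation}\label{nL}
n_L(s)=\frac1{|\Lambda|}\,\EE\,\#\{f\in[0,1]:\text{an avalanche of size at least $s$ occurs at }f\}.
\end{equation}

Both predictions have been tested numerically. Droplets in planar periodic media were computed by Middleton \cite{Mid} and by Schwarz, Karrenbauer, Schehr and Rieger \cite{SKSR}. The latter found that their energy stays bounded as their size grows. Domain wall energies in dimension three were studied in \cite{MMZ}, and static avalanches in \cite{LMW}. On the rigorous side, Dembin, Elboim, Hadas and Peled \cite{DEHP} proved versions of the scaling relation between ground energy fluctuations and height fluctuations, together with upper bounds on the heights that cover periodic disorder. These results do not determine $\theta$ or $\tau$. To our knowledge, neither exponent has been established for a periodic medium in dimension two or three.

The purpose of this paper is to prove both predictions for the model (\ref{H}).

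\begin{thm}\label{thdrop}
Let $d\in\{2,3\}$. There exist $\delta_0>0$ and $\ell_0<\infty$ such that, for $0<\delta\le\delta_0$, $\ell_0\le\ell\le L$ and $t>0$,
\begin{equation}\label{main1}
1-e^{-t}\le\PP\big(\cE_\ell\le t\,\ell^{d-2}\big)\le\delta^{-2}\,t .
\end{equation}
Moreover, $\lim_{t\downarrow0}t^{-1}\PP(\cE_\ell\le t\,\ell^{d-2})$ exists and lies in $[1,\delta^{-2}]$.
\end{thm}

\begin{rem}
Integrating (\ref{main1}) gives $\frac12\delta^2\ell^{d-2}\le\EE\cE_\ell\le\ell^{d-2}$. Thus $\theta=0$ in dimension two and $\theta=1$ in dimension three, without logarithmic corrections and uniformly in $L$. For $0<T\le1$, a droplet of size $\ell$ and energy at most $T$ exists with probability of order $T\ell^{-\theta}$. This is the quantity from which droplet theory derives its thermal predictions.
\end{rem}

\begin{thm}\label{thaval}
Let $d\in\{2,3\}$ and let $n_L(s)$ be defined in (\ref{nL}). There exists $c_0>0$ such that, uniformly in $L$ and $1\le s\le c_0L^d$,
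\begin{equation}\label{main2}
n_L(s)=\frac1{4\pi}\log\frac{L^2}{s}+O(1)\quad\text{if }d=2,
\qquad\qquad n_L(s)\asymp s^{-1/3}\quad\text{if }d=3 .
\end{equation}
\end{thm}

\begin{rem}
For a large constant $M$, (\ref{main2}) gives
\[
n_L(s)-n_L(Ms)\asymp s^{2/d-1},\qquad 1\le s\le c_0L^d/M .
\]
Hence $\tau=1$ for $d=2$ and $\tau=4/3$ for $d=3$, which is (\ref{NF}) with $\zeta=0$. Both values differ from the mean field value $3/2$. Here the large scale cutoff is set by the box, whereas \cite{LW} uses a harmonic well.
\end{rem}

\begin{rem}
The theorems concern zero temperature and the exact form (\ref{H}). We do not treat smooth pinning potentials or volume fractions $\delta$ close to one. We also do not prove that $\cE_\ell/\ell^{d-2}$ converges in law.
\end{rem}

The proofs start from the fact that the elastic forces in the ground state are uniformly distributed on a zonotope. The facet on which $\cE(A)=0$ has volume proportional to the number of two-component spanning forests with $A$ as a component. This number gives both the density of $\cE(A)$ at zero and the rate of the avalanche $A$. Convexity of the zonotope then turns the density at zero into a bound on the whole law of the droplet energy. A related use of symmetry and log-concavity, for Gaussian spin glasses, appears in \cite{AL}.

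It remains to estimate the size of a forest component. These components also describe waves of topplings in the Abelian sandpile, where the values $1$ and $4/3$ were predicted in \cite{KLGP}. Their first two moments were computed in \cite{KKW}, and tail bounds were proved in \cite{BHJ}. In dimension three, Li, Liu and Shiraishi \cite{LLS} recently determined the tail exponents up to subpolynomial errors. Theorem \ref{thdrop} requires subtracting two tails, so we need estimates up to constants. We prove them directly.

The paper is arranged as follows. Section \ref{sec2} introduces the forests, relates them to the ground state, and states the tail estimates. Theorems \ref{thdrop} and \ref{thaval} are deduced in Section \ref{sec3}. The propositions of Section \ref{sec2} are proved in Section \ref{sec4}, and its lemmas in Appendix \ref{app}.

The letters $c$ and $C$ denote positive constants that depend only on $d$ and may change from line to line. The same holds for the constants implicit in $O(\cdot)$. We write $x\asymp y$ when $cy\le x\le Cy$. For $A\subseteq\Lambda$, let $\partial A$ be the set of edges of $\Z^d$ with exactly one endpoint in $A$, and put $z(A)=\sum_{x\in A}z_x$ for $z\in\R^\Lambda$. The law of simple random walk started at $w$ is $P_w$, and $\LE$ denotes chronological loop erasure.

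\section{Technical tools and preliminary results}\label{sec2}

This section collects the statements from which the main results follow.

\subsection{Two-component spanning forests}\label{sec21}

Let $\mathbb G$ be the multigraph obtained from $\Z^d$ by merging all vertices outside $\Lambda$ into one vertex $*$ and deleting loops. Orient its edges arbitrarily. Define $b_e\in\R^\Lambda$ by $\langle b_e,u\rangle=\nabla_eu$, where $\nabla_eu$ is the increment of $u$ along $e$. Then
\[
H(u)=\tfrac12\langle u,Qu\rangle,\qquad Q=\sum_e b_eb_e^{\mathsf T}.
\]
The matrix $G=Q^{-1}$ equals $1/(2d)$ times the Green function of simple random walk killed outside $\Lambda$. By the matrix-tree theorem, $\kappa=\det Q$ is the number of spanning trees of $\mathbb G$.

Let $\mu=\mu_\Lambda$ be the measure that gives mass $1/\kappa$ to every spanning forest of $\mathbb G$ with exactly two components. Let $\sA$ be the vertex set of the component that does not contain $*$. It is a connected subset of $\Lambda$. We abbreviate $\mu(A)=\mu(\sA=A)$, and $\mu(\cD)=\mu(\sA\in\cD)$ for a family $\cD$ of sets.

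The forests with $x\in\sA$ are the spanning trees of the graph in which $x$ is merged with $*$. Hence $\mu(x\in\sA)=G(x,x)$. The normalized restriction of $\mu$ to $\{x\in\sA\}$ is sampled by Wilson's algorithm \cite{Wil}. One starts from the covered set $\{x\}\cup\Lambda^c$ and takes the vertices in any order. From each vertex one runs a simple random walk until it hits the covered set, and adds its loop erasure to that set. Starting with $y$ gives the known identity (see \cite{KKW})
\begin{equation}\label{twopoint}
\mu(x,y\in\sA)=G(x,y).
\end{equation}

We use standard random walk estimates; see \cite{LL}. If $d=2$, then
\begin{equation}\label{green2}
G(0,w)=\frac1{2\pi}\log\frac{L}{\|w\|+1}+O(1),\qquad w\in\Lambda .
\end{equation}
If $d=3$, then
\begin{equation}\label{green3}
G(0,w)\asymp\frac1{\|w\|+1},\qquad \|w\|\le L/2 .
\end{equation}
For $g\ge0$ and an integer $m\ge1$, let $\bar g$ be the average of $g$ over $B(w,m)$. Then
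\begin{align}
g(w)&\le C\bar g\qquad\text{if $g$ is subharmonic on }B(w,m),\label{sub}\\
g(w)&\ge c\,\bar g\qquad\ \text{if $g$ is superharmonic on }B(w,2m).\label{super}
\end{align}
Inequality (\ref{sub}) holds because the exit law of a box of radius $k\ge1$, seen from its center, is bounded by $Ck^{1-d}$. Inequality (\ref{super}) follows from the heat kernel lower bound for the walk killed outside $B(w,2m)$.

We need two lemmas. The first compares different boxes.

\begin{lemma}\label{lemmono}
Let $\Lambda\subseteq\Lambda'$ be boxes with arbitrary centers, and let $x\in\Lambda$. Then, for every $s$,
\[
\mu_\Lambda(x\in\sA,\ |\sA|\ge s)\le\mu_{\Lambda'}(x\in\sA,\ |\sA|\ge s).
\]
\end{lemma}

The second shows that the branches of a sparse random set of vertices are hard to avoid.

\begin{lemma}\label{lemnet}
Let $d\in\{2,3\}$, $B(z,\rho)\subseteq\Lambda\setminus\{0\}$ and $0<p\le1$. Suppose that Wilson's algorithm, started from $\{0\}\cup\Lambda^c$, has so far covered the set $R$. Mark each vertex of $B(z,\rho)$ independently with probability $p$. Continue the algorithm from all marked vertices, and let $R'$ be the resulting covered set. Given $R$, the probability that an independent simple random walk from $z$ leaves $B(z,\rho)$ without hitting $R'$ is at most $C\exp(-c\rho\,p^{1/d})$.
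\end{lemma}

\subsection{The ground state, its excitations and its jumps}\label{sec22}

The statements of this subsection hold in every dimension. Put $N=|\Lambda|$ and define the zonotope
\[
\cZ=\Big\{\sum_et_eb_e:\ |t_e|\le\tfrac12\text{ for all }e\Big\}\subset\R^\Lambda .
\]
For a nonempty set $A\subseteq\Lambda$, let $F_A=\{z\in\cZ:z(A)=-\frac12|\partial A|\}$. The next lemma is essentially the classical description of the Voronoi cell of the cut lattice of a graph \cite{BHN,CS}. We include a proof in the appendix.

\begin{lemma}\label{lemzono}
The following hold.
\begin{enumerate}
\item[(a)] $\cZ=\{z:|z(A)|\le\frac12|\partial A|\text{ for all }A\subseteq\Lambda\}$.
\item[(b)] A vector $u$ minimizes $H$ over $u+\Z^\Lambda$ if and only if $Qu\in\cZ$. It is the only minimizer if $Qu$ is an interior point of $\cZ$.
\item[(c)] $\vol_N(\cZ)=\kappa$, and $Q\varphi$ is uniformly distributed on $\cZ$.
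\item[(d)] $\vol_{N-1}(F_A)=\kappa\sqrt{|A|}\,\mu(A)$.
\end{enumerate}
\end{lemma}

The following two propositions connect droplets and avalanches with $\mu$.

\begin{prop}\label{propdrop}
Let $\cD$ be a nonempty family of nonempty subsets of $\Lambda$, and put $\cE_\cD=\min_{A\in\cD}\cE(A)$. Then
\begin{equation}\label{dens}
\lim_{t\downarrow0}t^{-1}\,\PP(\cE_\cD\le t)=\mu(\cD),
\end{equation}
and
\begin{equation}\label{exptail}
\PP(\cE_\cD>t)\le e^{-\mu(\cD)t},\qquad t\ge0 .
\end{equation}
\end{prop}

\begin{prop}\label{propaval}
Almost surely, $f\mapsto\varphi^f$ is piecewise constant and each of its jumps equals $\one_A$ for some $A\subseteq\Lambda$. The expected number of $f\in[0,1]$ at which the jump $\one_A$ occurs is $|A|\,\mu(A)$.
\end{prop}

\subsection{The size of the component}\label{sec23}

For an integer $r\ge1$, define the event
\[
\cA_r=\{0\in\sA,\ \sA\not\subseteq B_{8r}\}.
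\]
The main estimate is the following bound. In the plane $\mu(\cA_r)$ diverges with $L$, but the divergent part comes from components that also contain any given vertex of $B_r$.

\begin{prop}\label{proparm}
Let $L\ge40r$. If $d=3$, then $\mu(\cA_r)\le C/r$. If $d=2$, then
\begin{equation}\label{arm2a}
\mu(\cA_r,\ y\notin\sA)\le C\qquad\text{for every }y\in B_r,
\end{equation}
and
\begin{equation}\label{arm2b}
\mu(\cA_r)=\frac1{2\pi}\log\frac Lr+O(1).
\end{equation}
\end{prop}

Together with (\ref{twopoint}), this determines the tail of the volume.

\begin{prop}\label{propvol}
Put $q_L(s)=\mu_{B_L}(0\in\sA,\ |\sA|\ge s)$. There exists $c_1>0$ such that, for $1\le s\le c_1L^d$,
\[
q_L(s)=\frac1{4\pi}\log\frac{L^2}s+O(1)\quad\text{if }d=2,\qquad\qquad q_L(s)\asymp s^{-1/3}\quad\text{if }d=3 .
\]
\end{prop}

Propositions \ref{propdrop}--\ref{propvol} are proved in Section \ref{sec4}.

\section{Proofs of the main results}\label{sec3}

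\subsection{Proof of Theorem \ref{thdrop}}

We prove the two inequalities in (\ref{main1}) separately.

{\bf Step 1}: We choose $\delta_0$ and $\ell_0$ so that
\begin{equation}\label{muD}
\mu(\cD_\ell)\ge\ell^{2-d}.
\end{equation}
By (\ref{exptail}), this gives the lower bound in (\ref{main1}).

\begin{proof}[Proof of (\ref{muD})]
Let $r=\lfloor\ell/40\rfloor$ and $s=\delta_0|B_\ell|$. We take $\delta_0\le3^{-d}c_1$, so that $s\le c_1L^d$. Once $\delta_0$ is fixed, we take $\ell_0\ge40$ so large that $s\ge1$. Then $\ell/80\le r\le L/40$.

Suppose that $0\in\sA$, that $|\sA|\ge s$, and that $\cA_r$ does not occur. Then $\sA$ is a connected subset of $B_{8r}\subseteq B_\ell$, so $\sA\in\cD_\ell$ for every $\delta\le\delta_0$. Hence
\[
\mu(\cD_\ell)\ge q_L(s)-\mu(\cA_r).
\]
We apply Propositions \ref{proparm} and \ref{propvol} to the right side. If $d=3$, it is at least $(c\delta_0^{-1/3}-C)/\ell$. If $d=2$, the terms containing $L$ cancel, and it is at least
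\[
\frac1{4\pi}\log\frac{r^2}{s}-C\ge\frac1{4\pi}\log\frac1{\delta_0}-C .
\]
The constants do not depend on $\delta_0$. Thus (\ref{muD}) holds when $\delta_0$ is small enough.
\end{proof}

{\bf Step 2}: We show that, for all $t>0$,
\begin{equation}\label{upper}
\PP(\cE_\ell\le t)\le\delta^{-2}\ell^{2-d}\,t .
\end{equation}
The argument uses the statistical tilt symmetry of the model; see \cite{DEHP,SVBO}.

\begin{proof}[Proof of (\ref{upper})]
Let $\chi$ be the function that vanishes outside $B_\ell$ and satisfies $Q\chi=1$ on $B_\ell$. The maximum principle gives $0\le\chi_x\le\frac12((\ell+1)^2-x_1^2)$ on $B_\ell$. Therefore
\[
H(\chi)=\frac12\sum_{x\in B_\ell}\chi_x\le\frac14(\ell+1)^2|B_\ell| .
\]
For $\lambda>0$, define
\[
\Gamma=H(\varphi)-\lambda\langle Q\chi,\varphi\rangle-\min_{u\in a+\Z^\Lambda}\big(H(u)-\lambda\langle Q\chi,u\rangle\big)\ge0 .
\]
We have $H(u)-\lambda\langle Q\chi,u\rangle=H(u-\lambda\chi)-\lambda^2H(\chi)$. Modulo $\Z^\Lambda$, the vector $a-\lambda\chi$ has the same law as $a$. Hence $\min_uH(u-\lambda\chi)$ has the same law as $H(\varphi)$. Also $\EE\varphi=0$, because $\cZ$ is symmetric. It follows that
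\[
\EE\Gamma=\lambda^2H(\chi).
\]
Taking $u=\varphi+\one_A$ shows that $\Gamma\ge\lambda|A|-\cE(A)$ for every $A\subseteq B_\ell$. Choose $\lambda=2t/(\delta|B_\ell|)$. Then $\cE_\ell\le t$ implies $\Gamma\ge t$, and Markov's inequality yields
\[
\PP(\cE_\ell\le t)\le\frac{\lambda^2H(\chi)}t\le\frac{(\ell+1)^2\,t}{\delta^2(2\ell+1)^d}\le\delta^{-2}\ell^{2-d}\,t .\qedhere
\]
\end{proof}

Steps 1 and 2 give (\ref{main1}). The limit in the theorem exists by (\ref{dens}), and (\ref{main1}) shows that it lies in $[1,\delta^{-2}]$. This proves Theorem \ref{thdrop}.

\subsection{Proof of Theorem \ref{thaval}}

Take $c_0=2^{-d}c_1$. By Proposition \ref{propaval},
\[
n_L(s)=\frac1{|\Lambda|}\sum_{|A|\ge s}|A|\,\mu(A)=\frac1{|\Lambda|}\sum_{x\in\Lambda}\mu(x\in\sA,\ |\sA|\ge s).
\]
Put $L_x=L-\|x\|$, so that $B(x,L_x)\subseteq\Lambda\subseteq B(x,2L)$. Lemma \ref{lemmono} gives
\begin{equation}\label{sandwich}
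\frac1{|\Lambda|}\sum_{x\in\Lambda}q_{L_x}(s)\le n_L(s)\le q_{2L}(s).
\end{equation}
The upper bounds in (\ref{main2}) now follow from Proposition \ref{propvol}.

Let $d=3$. A positive fraction of the vertices satisfy $L_x\ge L/2$. For these vertices $s\le c_1L_x^3$, so $q_{L_x}(s)\ge cs^{-1/3}$. This gives the lower bound.

Let $d=2$. For every $x\in\Lambda$ we have
\[
q_{L_x}(s)\ge\frac1{4\pi}\log\frac{(L_x+1)^2}s-C .
\]
Indeed, this is Proposition \ref{propvol} when $s\le c_1L_x^2$, and otherwise the right side is negative for large $C$. The average of $\log(L_x+1)$ over $x\in\Lambda$ is $\log L+O(1)$. The lower bound follows from (\ref{sandwich}), and Theorem \ref{thaval} is proved.

\section{Proofs of Propositions \ref{propdrop}--\ref{propvol}}\label{sec4}

\subsection{Proof of Proposition \ref{propdrop}}

\begin{proof}
Put $z=Q\varphi$, which is uniform on $\cZ$ by Lemma \ref{lemzono}(c). Since $\langle\one_A,Q\one_A\rangle=|\partial A|$, we have
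\begin{equation}\label{affine}
\cE(A)=z(A)+\tfrac12|\partial A| .
\end{equation}
The gradient of this affine function has length $\sqrt{|A|}$. Hence
\[
\PP(\cE(A)\le t)=\frac1{\kappa\sqrt{|A|}}\int_0^t\vol_{N-1}\big\{z\in\cZ:z(A)+\tfrac12|\partial A|=v\big\}\,dv .
\]
As $v\downarrow0$, the integrand tends to $\vol_{N-1}(F_A)$. By Lemma \ref{lemzono}(d),
\[
\PP(\cE(A)\le t)=\mu(A)t+o(t).
\]
If $A\ne A'$ are nonempty, then $\one_A$ and $\one_{A'}$ are linearly independent. Since $\cZ$ is bounded, $\PP(\cE(A)\le t,\ \cE(A')\le t)=o(t)$. The family $\cD$ is finite, so the Bonferroni inequalities give (\ref{dens}).

By (\ref{affine}), $\cE_\cD$ is a concave function of $z$. The sets $K_t=\{z\in\cZ:\cE_\cD>t\}$ are therefore convex and satisfy
\[
(1-\alpha)K_t+\alpha K_{t'}\subseteq K_{(1-\alpha)t+\alpha t'},\qquad 0\le\alpha\le1 .
\]
By the Brunn--Minkowski inequality, $t\mapsto\log\PP(\cE_\cD>t)$ is concave on $[0,\infty)$. By (\ref{dens}), it vanishes at zero and has right derivative $-\mu(\cD)$ there. It lies below its tangent at zero, which is (\ref{exptail}).
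\end{proof}

\subsection{Proof of Proposition \ref{propaval}}

\begin{proof}
Let $\one=\one_\Lambda$. The difference $H_f(u)-H(u-fG\one)$ does not depend on $u$. By Lemma \ref{lemzono}(b), a configuration $u$ minimizes $H_f$ if and only if
\[
z(u,f):=Qu-f\one\in\cZ,
\]
and it is the only minimizer when $z(u,f)$ is an interior point. In particular, only finitely many configurations are minimizers for $f$ in a bounded interval.

The union of the lines in direction $\one$ that meet a face of $\cZ$ of dimension at most $N-2$ is a null set. So almost surely, for every $u\in a+\Z^\Lambda$, the line $f\mapsto z(u,f)$ meets the boundary of $\cZ$ only in relative interiors of facets. By Lemma \ref{lemzono}(a), every facet has the form $F_A$ or $-F_A$. Along the line, the sum of the coordinates in $A$ is strictly decreasing. Thus a line that meets $\cZ$ enters the interior through some facet $-F_{A'}$ and leaves through some facet $F_A$.

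Suppose that the line of $u$ leaves through $F_A$ at force $f$. Then $H_f(u+\one_A)=H_f(u)$, so $u+\one_A$ is also a minimizer. Its vector $z(u+\one_A,f)=z(u,f)+Q\one_A$ lies in $-F_A$. Hence the line of $u+\one_A$ enters the interior of $\cZ$ at $f$, and the ground state jumps from $u$ to $u+\one_A$. Every jump arises in this way.

The number of jumps $\one_A$ with $f\in[0,1]$ is therefore the number of $u\in a+\Z^\Lambda$ for which $Qu$ lies in the prism $F_A+[0,1]\one$. Since $a$ is uniform on the unit cube, the expectation of this number is the volume of the prism divided by $\det Q=\kappa$. The prism has height $\langle\one,\one_A\rangle/\sqrt{|A|}=\sqrt{|A|}$. By Lemma \ref{lemzono}(d), the expectation equals $|A|\,\mu(A)$.
\end{proof}

\subsection{Proof of Proposition \ref{proparm}}

\begin{proof}
If $d=3$, let $\cY=\{0\in\sA\}$. If $d=2$, fix $y\in B_r$ and let $\cY=\{0\in\sA,\ y\notin\sA\}$. We shall prove that
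\begin{equation}\label{armgoal}
\mu(\cA_r\cap\cY)\le Cr^{2-d}.
\end{equation}
We test $\sA$ against finer and finer sets of vertices, as in Schramm's finiteness argument \cite{Sch}. Our test sets are random. Random marks have also been used to study wave volumes in \cite{GP}.

{\bf Step 1}: We claim that
\begin{equation}\label{onept}
\mu(\cY,\ v\in\sA)\le Cr^{2-d},\qquad 4r\le\|v\|\le10r .
\end{equation}
For $d=3$ this follows from (\ref{twopoint}) and (\ref{green3}).

For $d=2$, start Wilson's algorithm with $v$ and then $y$. The event $\{0,v\in\sA\}$ has mass $G(0,v)\le C\log(L/r)$. On this event the first branch $\gamma$ is a lattice path from $v$ to $0$. Then $y\notin\sA$ if and only if the walk from $y$ leaves $\Lambda$ before hitting $\gamma$. The probability of this is at most
\[
\pi:=\max_{\|w\|=20r}P_w(\text{the walk leaves $\Lambda$ before hitting }\gamma).
\]
From distance $20r$, the walk leaves $\Lambda$ before hitting $B_{10r}$ with probability at most $C/\log(L/r)$. From distance $10r$, with probability at least $c$ it makes a circuit around the origin in $B_{3r}\setminus B_r$ before returning to distance $20r$. Such a circuit meets $\gamma$. Therefore $\pi\le C/\log(L/r)+(1-c)\pi$. Hence $\pi\le C/\log(L/r)$, and (\ref{onept}) follows.

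{\bf Step 2}: Suppose that $B(z,\rho)\subseteq\{w:6r\le\|w\|\le10r\}$. Mark each vertex of $B(z,\rho)$ independently with probability $p$. From now on $\mu$ also includes the average over marks. We claim that
\begin{equation}\label{marked}
\mu(\cY,\ z\in\sA,\ \sA\text{ contains no marked vertex})\le Cr^{2-d}\exp(-c\rho\,p^{1/d}).
\end{equation}
Run Wilson's algorithm first from $y$ if $d=2$, and let $R$ be the covered set. If $d=3$, let $R=\{0\}\cup\Lambda^c$. Given $0\in\sA$, the event $\cY$ is decided at this stage. Define
\[
g(w)=P_w(\text{the walk first hits $R$ at the vertex }0).
\]
Continue from the marked vertices, obtaining the covered set $R'$, and then from $z$.

On the event in (\ref{marked}), no vertex of $R'\setminus\{0\}$ belongs to $\sA$. So the walk from $z$ leaves $B(z,\rho)$ without hitting $R'$. It exits at a point of norm at least $5r$, and from there it first hits $R$ at $0$. By Lemma \ref{lemnet} and the strong Markov property, the left side of (\ref{marked}) is at most
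\begin{equation}\label{maxg}
C\exp(-c\rho\,p^{1/d})\int_{\cY}\max_{\|w\|\ge5r}g(w)\,d\mu .
\end{equation}
The function $g$ is nonnegative, subharmonic off the origin, and zero outside $\Lambda$. The maximum principle and (\ref{sub}) give
\[
\max_{\|w\|\ge5r}g(w)=\max_{\|w\|=5r}g(w)\le Cr^{-d}\sum_{4r\le\|v\|\le6r}g(v).
\]
By Wilson's algorithm, $\int_\cY g(v)\,d\mu=\mu(\cY,\ v\in\sA)$. Thus (\ref{onept}) bounds the integral in (\ref{maxg}) by $Cr^{2-d}$, which proves (\ref{marked}).

{\bf Step 3}: Let $k_*$ be the smallest integer $k\ge0$ with $4^k\ge r$. For $0\le k\le k_*$, put
\[
\rho_k=2^{-k}r,\qquad p_k=\min\{1,(4^k/r)^d\},\qquad
\Sigma_k=\big\{w:\ \big|\|w\|-8r\big|\le2\rho_k\big\}.
\]
Let $N_k$ contain each vertex of $\Sigma_k$ with probability $p_k$, independently over vertices and over $k$. We have $p_k|\Sigma_k|\le C4^{dk}$. For $k<k_*$ we also have $\rho_kp_k^{1/d}=2^k$, and
\[
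B(z,\rho_k)\subseteq\Sigma_k\subseteq\Sigma_0=\{w:6r\le\|w\|\le10r\},\qquad z\in\Sigma_{k+1}.
\]

On $\cA_r$, the connected set $\sA$ contains a vertex of norm $8r$. Since $p_{k_*}=1$, it meets $N_{k_*}$. So either $\sA$ meets $N_0$, or for some $k<k_*$ it misses $N_k$ and meets $N_{k+1}$. By (\ref{onept}) and (\ref{marked}),
\begin{align*}
\mu(\cA_r\cap\cY)&\le p_0\sum_{z\in\Sigma_0}\mu(\cY,\ z\in\sA)
+\sum_{k<k_*}p_{k+1}\sum_{z\in\Sigma_{k+1}}\mu(\cY,\ z\in\sA,\ \sA\cap N_k=\emptyset)\\
&\le Cr^{2-d}\Big(1+\sum_{k\ge0}4^{dk}e^{-c2^k}\Big)\le Cr^{2-d}.
\end{align*}
This proves (\ref{armgoal}), and with it the bound for $d=3$ and (\ref{arm2a}).

Finally, let $d=2$, and choose $y$ and $w$ with $\|y\|=r$ and $\|w\|=8r+1$. By (\ref{twopoint}) and (\ref{arm2a}),
\[
G(0,w)\le\mu(\cA_r)\le G(0,y)+C .
\]
Now (\ref{arm2b}) follows from (\ref{green2}).
\end{proof}

\subsection{Proof of Proposition \ref{propvol}}

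\begin{proof}
Each radius $r$ chosen below satisfies $r\asymp s^{1/d}$. We take $c_1$ so small that $L\ge40r$ in every case.

We begin with the upper bounds. If $s\le|B_8|$, we use $q_L(s)\le G(0,0)$ together with (\ref{green2}) and (\ref{green3}). Otherwise, let $r$ be the largest integer with $|B_{8r}|<s$. Then $q_L(s)\le\mu(\cA_r)$, and Proposition \ref{proparm} applies.

For the lower bound in dimension three, let $L\ge40r$ and put
\[
S=B_{9r}\setminus B_{8r},\qquad V=|\sA\cap S|/|S|\in[0,1].
\]
By (\ref{twopoint}) and (\ref{green3}), $\int_{\{0\in\sA\}}V\,d\mu\ge c_2/r$ for a constant $c_2>0$. By Proposition \ref{proparm},
\[
\mu(0\in\sA,\ V>0)\le\mu(\cA_r)\le C_2/r .
\]
We may assume that $C_2\ge c_2$. With $\eta=c_2/(2C_2)$ we obtain
\[
\mu(0\in\sA,\ V\ge\eta)\ge\frac{c_2}r-\eta\,\frac{C_2}r=\frac{c_2}{2r}.
\]
Since $|S|\ge r^3$, this gives $q_L(\eta r^3)\ge c_2/(2r)$. It remains to take $r=\lceil(s/\eta)^{1/3}\rceil$.

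In dimension two, take $r=\lceil\sqrt s\,\rceil$. If $|\sA|<s$, then at least half of $B_r$ lies outside $\sA$. By (\ref{arm2a}),
\[
\mu(\cA_r,\ |\sA|<s)\le\frac2{|B_r|}\sum_{y\in B_r}\mu(\cA_r,\ y\notin\sA)\le C .
\]
Hence $q_L(s)\ge\mu(\cA_r)-C$, and (\ref{arm2b}) completes the proof.
\end{proof}

\appendix
\section{Proofs of Lemmas \ref{lemmono}--\ref{lemzono}}\label{app}

\subsection{Proof of Lemma \ref{lemmono}}

\begin{proof}
We use the cycle popping form of Wilson's algorithm \cite{Wil}. Place at each vertex of $\Lambda'\setminus\{x\}$ an infinite stack of independent arrows, each pointing to a uniformly chosen neighbour. Whenever the top arrows form a cycle, they may be removed. Almost surely this procedure terminates, with an outcome that does not depend on the order of removal. The final top arrows form a sample from $\mu_{\Lambda'}(\,\cdot\mid x\in\sA)$.

Remove first only the cycles inside $\Lambda\setminus\{x\}$, until none is left. The top arrows on $\Lambda\setminus\{x\}$ then form a sample from $\mu_\Lambda(\,\cdot\mid x\in\sA)$. A vertex whose arrows lead to $x$ at this moment never lies on a cycle afterwards. So the component of $x$ can only grow. Moreover, the total mass $\mu_\Lambda(x\in\sA)=G(x,x)$ increases with the box. The lemma follows.
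\end{proof}

\subsection{Proof of Lemma \ref{lemnet}}

We first treat a single branch. In dimension three we adapt the exchange argument of Lyons, Peres and Schramm \cite{LPS}.

\begin{lemma}\label{lemone}
Let $d\in\{2,3\}$. There exist an integer $K\ge3$ and $c>0$ with the following property. Let $w\in\Z^d$ and let $m\ge1$ be an integer. Let $R\subseteq\Z^d$ have finite complement, and suppose that each connected component of $R$ contains a vertex outside $B(w,Km)$. Let $X$ be a simple random walk started at a uniform point of $B(w,m)$ and stopped on hitting $R$. Then, with probability at least $c$, an independent simple random walk $Y$ from $w$ hits $R\cup\LE(X)$ before leaving $B(w,Km)$.
\end{lemma}

\begin{proof}
Let $d=2$ and $K=3$. The set $R\cup\LE(X)$ contains a lattice path from $B(w,m)$ to the complement of $B(w,3m)$. With probability at least $c$, the walk $Y$ makes a circuit around $B(w,m)$ before leaving $B(w,3m)$. This circuit meets the path.

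Let $d=3$. Given $X$, the probability in question is a superharmonic function of the starting point of $Y$ in $B(w,Km)$. By (\ref{super}), we may therefore start $Y$ at an independent uniform point of $B(w,m)$. We also stop $Y$ on hitting $R$, so that $X$ and $Y$ have the same law.

Put $U=B(w,2m)$, and let $\sigma_X$ and $\sigma_Y$ be the hitting times of $R\cup U^c$. If $Y$ hits $R$ before leaving $U$ with probability at least $1/2$, we are done. Assume the contrary. By Kolmogorov's inequality, an unstopped walk from $B(w,m)$ stays in $U$ up to time $m^2/4$ with probability at least $3/4$. Hence $\EE\sigma_Y\ge m^2/16$.

Let $I$ be the number of pairs $(i,j)$ with $i<\sigma_X$, $j<\sigma_Y$ and $X_i=Y_j$. Let $h(v)$ be the expected number of visits of $Y$ to $v$ before $\sigma_Y$. The Cauchy--Schwarz inequality gives
\[
\EE I=\sum_{v\in U}h(v)^2\ge\frac{(\EE\sigma_Y)^2}{|U|}\ge cm .
\]
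Let $g_0$ be the Green function of simple random walk on $\Z^3$. For a walk started at $x$, the expected product of the numbers of visits to $v$ and $v'$ is at most $(g_0(x,v)+g_0(x,v'))g_0(v,v')$. Using the Cauchy--Schwarz inequality again, we get
\[
\EE I^2\le4\Big(\max_{v\in U}\sum_{v'\in U}g_0(v,v')^2\Big)^2\le Cm^2 .
\]

Consider a pair $(i,j)$ counted by $I$, and let $\gamma=\LE(X_0,\dots,X_i)$. This path lies in $U$ and ends at $X_i=Y_j$. Let $\alpha$ be the smallest index such that $\gamma_\alpha$ is visited by $(X_n)_{n\ge i}$. Define $\beta$ in the same way from $(Y_n)_{n\ge j}$. Given $X_0,\dots,X_i$ and $Y_0,\dots,Y_j$, the two continuations are independent and identically distributed. So $\beta\le\alpha$ with conditional probability at least $1/2$.

Let $I'\le I$ count the pairs for which $\beta\le\alpha$. Then $\EE I'\ge\frac12\EE I$, and
\[
\PP(I'>0)\ge\frac{(\EE I')^2}{\EE I^2}\ge c_3,
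\]
where $c_3>0$ does not depend on $K$. The path $(\gamma_0,\dots,\gamma_\alpha)$ is an initial segment of $\LE(X)$. Thus, on $\{I'>0\}$, the walk $Y$ visits a vertex $\gamma_\beta\in\LE(X)\cap U$.

The probability that $Y$ returns to $U$ after leaving $B(w,Km)$ is at most $C/K$. Choose $K$ so that $C/K\le c_3/2$. Then, with probability at least $c_3/2$, the visit occurs before $Y$ leaves $B(w,Km)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemnet}]
Let $K$ be as in Lemma \ref{lemone}, and put
\[
m=\lceil p^{-1/d}\rceil\le2p^{-1/d},\qquad J=\Big\lfloor\frac{\rho}{(K+1)m}\Big\rfloor .
\]
Let $Y$ be the walk from $z$. For $0\le j\le J$, let $t_j$ be the first time at which $\|Y-z\|=j(K+1)m$, and put $w_j=Y_{t_j}$. For $j<J$, the boxes $B(w_j,m)$ are disjoint and $B(w_j,Km)\subseteq B(z,\rho)$. Moreover, after time $t_j$ the walk leaves $B(w_j,Km)$ no later than $t_{j+1}$.

We construct $Y$ and the branches together, in stages $j=0,\dots,J-1$. At stage $j$ we reveal the marks in $B(w_j,m)$, which have not been examined before. If there are any, we choose one of the marked vertices uniformly and run Wilson's algorithm from it. We then run $Y$ from time $t_j$ to time $t_{j+1}$. After the last stage we run the algorithm from the remaining marked vertices.

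Given $Y$, the marks and the choices, this is Wilson's algorithm from the marked vertices in a particular order. The law of $R'$ does not depend on that order. Hence $R'$ has the required law and is independent of $Y$.

Condition on the stages before stage $j$. Since $pm^d\ge1$, the box $B(w_j,m)$ contains a mark with probability at least $1-e^{-1}$. In that case the chosen vertex is uniform on the box. Each component of the current covered set contains $0$ or a vertex outside $\Lambda$, so Lemma \ref{lemone} applies. Therefore, with conditional probability at least $c$, the walk $Y$ hits the covered set during stage $j$ while still inside $B(z,\rho)$.

The covered set is always contained in $R'$. So $Y$ leaves $B(z,\rho)$ without hitting $R'$ with probability at most $(1-c)^J\le C\exp(-c\rho\,p^{1/d})$.
\end{proof}

\subsection{Proof of Lemma \ref{lemzono}}

\begin{proof}
(a) The support function of $\cZ$ is $\xi\mapsto\frac12\sum_e|\nabla_e\xi|$. Taking $\xi=\pm\one_A$ shows that every $z\in\cZ$ satisfies the stated inequalities. Conversely, suppose that $z$ satisfies them. Decomposing $\xi\in\R^\Lambda$ into level sets gives
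\begin{align*}
\langle\xi,z\rangle&=\int_0^\infty\big(z(\{\xi>t\})-z(\{\xi<-t\})\big)\,dt\\
&\le\frac12\int_0^\infty\big(|\partial\{\xi>t\}|+|\partial\{\xi<-t\}|\big)\,dt=\frac12\sum_e|\nabla_e\xi| .
\end{align*}
Hence $z\in\cZ$.

(b) For $n\in\Z^\Lambda$,
\[
H(u+n)-H(u)=\langle n,Qu\rangle+\frac12\sum_e(\nabla_en)^2\ge\langle n,Qu\rangle+\frac12\sum_e|\nabla_en| .
\]
The right side is nonnegative if $Qu\in\cZ$. It is positive if $Qu$ is an interior point and $n\ne0$. Conversely, if $u$ is a minimizer, then taking $n=\pm\one_A$ and using (a) gives $Qu\in\cZ$.

(c) By (b), the integer translates of $Q^{-1}\cZ$ cover $\R^\Lambda$ and have disjoint interiors. So $Q^{-1}\cZ$ has volume one, and $\vol_N(\cZ)=\det Q=\kappa$. The ground state is the representative of $a$ modulo $\Z^\Lambda$ that lies in $Q^{-1}\cZ$. It is therefore uniform on this set.

(d) The face $F_A$ is a translate of the zonotope generated by the vectors $b_e$ with $e\notin\partial A$. By Shephard's formula \cite{She}, its $(N-1)$-dimensional volume is the sum of the volumes of the parallelepipeds spanned by $N-1$ linearly independent generators. Such a set of generators corresponds to a spanning forest of $\mathbb G$ with two components that uses no edge of $\partial A$. Equivalently, it corresponds to a forest with $\sA=A$. There are $\kappa\mu(A)$ of these.

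Adding an edge $e\in\partial A$ to such a forest gives a spanning tree, whose $N$ vectors have determinant $\pm1$. The distance from $b_e$ to the hyperplane $\{z(A)=0\}$ is $1/\sqrt{|A|}$. Thus each parallelepiped has volume $\sqrt{|A|}$, and (d) follows.
\end{proof}

\end{document}
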